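\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coroll}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\newtheorem{example}[prop]{Example}

\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\set}[2]{\left\{#1\,\middle|\,#2\right\}}
\newcommand{\iprod}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\Si}{Si}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\mlin}{\mathcal{L}}
\newcommand{\E}{\mathcal{E}}

\title{Eigenvalue matching by shifted inverses}
\author{Claude}
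\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  The eigenvalues of a normal $n\times n$ matrix $A$ and of an arbitrary
  matrix $B$ are shown to admit a pairing at distance at most
  $7\sqrt n\,\|A-B\|$. The previously known factor was $n$, and the order
  $\sqrt n$ is optimal. The proof follows a point in the numerical range of a
  shifted inverse while the shift moves through the resolvent set. It also
  confirms a conjecture of Herrero on the distance between normal and
  nilpotent matrices. For two normal matrices, a separate argument lowers the
  constant $2.91$ of Bhatia, Davis and Koosis to $1.91$. The sharpness of the
  square root is demonstrated with two weighted shifts.
\end{abstract}

\section{Introduction}

The eigenvalues of a normal matrix $A\in\C^{n\times n}$ are well conditioned.
By the Bauer--Fike theorem \cite{BF}, every eigenvalue of another matrix $B$
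lies within $\|A-B\|$ of some eigenvalue of $A$. This statement ignores
multiplicities, and it does not say that every eigenvalue of $A$ is
approximated. To compare the two spectra as a whole one uses the
\emph{optimal matching distance}
\[d(A,B)=\min_{\pi}\max_{1\le j\le n}|\alpha_{\pi(j)}-\beta_j|.\]
Here $\alpha_j$ and $\beta_j$ are the eigenvalues of $A$ and $B$, repeated
according to algebraic multiplicity, and $\pi$ runs through all permutations.
Errors from rounding or measurement need not preserve normality. One is
therefore led to the smallest constant $c_n$ such that
\begin{equation}\label{eq:problem}
  d(A,B)\le c_n\|A-B\|
\end{equation}
holds for all normal $A\in\C^{n\times n}$ and all $B\in\C^{n\times n}$.

Estimates of this type have a long history, for which we refer to
\cite{Bhatia,StewartSun}. For two Hermitian matrices, Weyl's inequality gives
the factor $1$. For two normal matrices, Bhatia, Davis and McIntosh \cite{BDM}
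found a factor which is independent of $n$. It was bounded by $2.91$ in
\cite{BDK}, and the exact limit of that method is $2.9038\ldots$ \cite{HB},
whereas Holbrook \cite{Holbrook} showed that the factor must exceed $1$. A
recent account is given in \cite{Tang}. If $A$ is Hermitian and $B$ is
arbitrary, then the best factor has the order $\log n$ by a theorem of Kahan
\cite{Kahan}.

For normal $A$ and arbitrary $B$ the order of growth has, to our knowledge,
remained open. The Bauer--Fike theorem and a continuity argument yield
$c_n\le 2n-1$. Sun \cite{Sun} solved the corresponding problem for the
Frobenius norm and deduced $c_n\le n$, and we know of no sublinear bound. In
the other direction, Herrero \cite[Section~2.3]{Herrero} used a technique of
Berg \cite{Berg} to find normal matrices of norm one within $O(n^{-1/2})$ of a
nilpotent matrix. He conjectured that this rate cannot be improved, which
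amounts to \eqref{eq:problem} with a factor $O(\sqrt n)$ in the special case
of nilpotent $B$.

In this article we determine the order of $c_n$. We prove that
\begin{equation}\label{eq:main}
  \tfrac17\sqrt n\le c_n\le 7\sqrt n\qquad\text{for all } n,
\end{equation}
see Theorem~\ref{theo:matching} and Example~\ref{ex:berg}. The new part is the
upper bound, which is smaller than $n$ for $n\geq50$. In it, $n$ may even be
replaced by the degree of the minimal polynomial of $B$. Herrero's conjecture
is obtained in Corollary~\ref{cor:herrero}, on Hilbert spaces of any dimension.

Our starting point is the idea of Frommer, Jacob, Vorberg, Wyss and Zwaan
\cite{FJVWZ} to enclose the pseudospectrum of an operator $T$ by means of the
numerical ranges of its shifted inverses $(T-z)^{-1}$. They intersect the
enclosures which belong to different shifts. We select one point of each
numerical range and follow it as $z$ varies. If $T$ is close to a normal
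operator, this produces a differential inequality, and a maximum principle
turns it into the enclosure
\begin{equation}\label{eq:intro-encl}
  \sigma_\eps(T)\subset U_{3\eps+2\gamma\sqrt m}(\sigma(T)),
\end{equation}
see Theorem~\ref{theo:enclosure}. Here $\sigma_\eps(T)$ is the
$\eps$-pseudospectrum, $U_\delta$ denotes a $\delta$-neighborhood, $m$ is the
degree of the minimal polynomial of $T$, and $\gamma$ measures the deviation
from normality.

The differential inequality is derived in Section~\ref{sec:numran} and the
enclosure in Section~\ref{sec:encl}. In Section~\ref{sec:matching} we apply
\eqref{eq:intro-encl} on a Krylov subspace of $B$ to obtain the matching.
Section~\ref{sec:normal} is a complement for two normal matrices. There we
refine the Fourier method of \cite{BDM,BDK} and show
$d(A,B)\le1.91\|A-B\|$; the optimal constant for that case is not determined
here. The last section contains the examples.

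The following notation is used in all sections. By $H\neq\{0\}$ we denote a
complex Hilbert space, with inner product linear in the first argument, and by
$\mlin(H)$ the bounded operators on it. Operators and matrices carry the
operator norm. For $T\in\mlin(H)$ we write $\sigma(T)$ for the spectrum,
$\varrho(T)$ for the resolvent set and
$W(T)=\set{\iprod{Tx}{x}}{\|x\|=1}$ for the numerical range. We put
\[\sigma_\eps(T)=\sigma(T)\cup
  \set{z\in\varrho(T)}{\|(T-z)^{-1}\|>1/\eps}\]
and $U_\delta(S)=\set{z\in\C}{\dist(z,S)<\delta}$. If $B$ is a matrix and
$G\subset\sigma(B)$, then $\E_B(G)$ is the sum of the generalized eigenspaces
of $B$ for the eigenvalues in $G$.

\section{The numerical range of the inverse under a moving shift}
\label{sec:numran}

In this section we relate the numerical range of $(T-z)^{-1}$ to the growth of
the resolvent. Since we shall pass to invariant subspaces later on, we need a
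notion of approximate normality which survives restriction.

Let $\gamma\geq0$. We call $T\in\mlin(H)$ \emph{hyponormal up to $\gamma$} if
\begin{equation}\label{eq:hypo}
  \|(T-z)^*x\|\le\|(T-z)x\|+\gamma\|x\|,\qquad z\in\C,\ x\in H.
\end{equation}

\begin{lemma}\label{lem:hypo}
  Let $T\in\mlin(H)$.
  \begin{enumerate}
  \item If $A\in\mlin(H)$ is normal, then $T$ is hyponormal up to $2\|A-T\|$.
  \item If $TT^*-T^*T\le\gamma^2I$, then $T$ is hyponormal up to $\gamma$.
  \item If $T$ is hyponormal up to $\gamma$, then so is its restriction to
    every closed invariant subspace $M$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Part (a) follows from $\|(A-z)^*x\|=\|(A-z)x\|$ and two applications of the
  triangle inequality. Part (b) follows from
  \[\|(T-z)^*x\|^2=\|(T-z)x\|^2+\iprod{(TT^*-T^*T)x}{x}.\]
  For (c) note that the adjoint of $(T-z)|_M$ is $P(T-z)^*|_M$, where $P$ is
  the orthogonal projection onto $M$.
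\end{proof}

To a shift $z\in\varrho(T)$ and a unit vector $y$ we assign a point of the
numerical range of the shifted inverse, together with its residual:
\begin{equation}\label{eq:omega}
  \omega=\iprod{(T-z)^{-1}y}{y}\in W((T-z)^{-1}),\qquad
  \nu=\|(T-z)^{-1}y-\omega y\|.
\end{equation}
Thus $\|(T-z)^{-1}y\|^2=|\omega|^2+\nu^2$. Our basic observation is that these
two numbers cannot both be small if $y$ is an approximate eigenvector:

\begin{prop}\label{prop:basic}
  Let $T$ be hyponormal up to $\gamma$, $z\in\varrho(T)$ and $\|y\|=1$. Then
  \begin{equation}\label{eq:basic}
    1\le\|(T-z)y\|\sqrt{|\omega|^2+\nu^2}+\gamma\nu.
  \end{equation}
\end{prop}
\begin{proof}
  Put $Y=T-z$, $a=\iprod{Yy}{y}$ and $u=Y^{-1}y-\omega y$. Then $u\perp y$ and
  $\|u\|=\nu$, so that
  \[1=\iprod{Y(\omega y+u)}{y}=\omega a+\iprod{u}{(Y-a)^*y}.\]
  From \eqref{eq:hypo} at the point $z+a$ we get
  \[1\le|\omega|\,|a|+\nu\|(Y-a)y\|+\gamma\nu.\]
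  Since $|a|^2+\|(Y-a)y\|^2=\|Yy\|^2$, the Cauchy--Schwarz inequality gives
  \eqref{eq:basic}.
\end{proof}

Now we let $y$ depend on the shift. Then $\omega$ and $\nu$ are given by
derivatives of a single real function.

\begin{lemma}\label{lem:derivatives}
  Let $T\in\mlin(H)$ and $\|x\|=1$. The function
  $\varphi(z)=\log\|(T-z)^{-1}x\|$ is smooth on $\varrho(T)$. If $\omega$ and
  $\nu$ are formed with $y=\e^{-\varphi(z)}(T-z)^{-1}x$, then
  \[\|(T-z)y\|=\e^{-\varphi(z)},\qquad|\nabla\varphi(z)|=|\omega|,\qquad
    \Delta\varphi(z)=2\nu^2.\]
\end{lemma}
\begin{proof}
  The first identity is clear. The function $f(z)=(T-z)^{-1}x$ is holomorphic,
  has no zeros, and satisfies $f'(z)=(T-z)^{-1}f(z)$. Taking Wirtinger
  derivatives of $2\varphi=\log\iprod{f}{f}$, we find
  \[2\,\partial\varphi=\frac{\iprod{f'}{f}}{\|f\|^2}=\omega,\qquad
    2\,\bar\partial\partial\varphi
    =\frac{\|f'\|^2}{\|f\|^2}-\frac{|\iprod{f'}{f}|^2}{\|f\|^4}=\nu^2.\]
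  It remains to use $|\nabla\varphi|=2|\partial\varphi|$ and
  $\Delta=4\bar\partial\partial$.
\end{proof}

\begin{remark}
  For every $\mu\in\C$ we have
  \[\|(\mu-(T-z)^{-1})y\|^2=|\mu-\omega|^2+\nu^2.\]
  The enclosures in \cite{FJVWZ} rest on the first summand, and we keep track
  of the second one as well. With $s=\e^{-\varphi(z)}$, inequality
  \eqref{eq:basic} implies $1\le s|\omega|+(s+\gamma)\nu$. Hence at every
  shift either $W((T-z)^{-1})$ contains a point of modulus at least $1/(2s)$,
  or $\Delta\varphi(z)\geq\frac12(s+\gamma)^{-2}$. The subharmonicity of
  $\varphi$ itself is classical, see \cite{TE}, and a second order expansion
  was used in \cite{CGJK} to study the local growth of the resolvent norm.
\end{remark}

\section{Pseudospectrum enclosures for algebraic operators}
\label{sec:encl}

In this section we turn the pointwise inequality \eqref{eq:basic} into
resolvent estimates. We say that $T\in\mlin(H)$ is \emph{algebraic of degree
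$m$} if it has a minimal polynomial
\[p(z)=(z-\lambda_1)\cdots(z-\lambda_m),\]
where the roots need not be distinct. In this case
$\sigma(T)=\{\lambda_1,\dots,\lambda_m\}$, and $p(z)(T-z)^{-1}$ is a
polynomial in $z$ with operator coefficients.

We compare $\varphi$ with a sum of radial functions centered at the roots.
Each of them is the logarithmic potential of a point mass minus that of the
same mass spread evenly over a disc. Comparison arguments of this kind are
familiar from the obstacle problem, see e.g.\ \cite{Caffarelli}.

\begin{prop}\label{prop:barrier}
  Let $T$ be algebraic of degree $m$ and hyponormal up to $\gamma$. Then
  \[\dist(z,\sigma(T))\le\sqrt m
    \left(\gamma+\frac{\sqrt{\e}}{\|(T-z)^{-1}\|}\right),
    \qquad z\in\varrho(T).\]
\end{prop}
\begin{proof}
  Consider the function
  \[g(t)=-\log t-\tfrac12(1-t^2),\qquad t>0,\]
  which satisfies $g(t)\geq g(1)=0$. We first show that
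  \begin{equation}\label{eq:g}
    g'(t)^2\le\e\bigl(\e^{2g(t)}-1\bigr),\qquad 0<t\le1.
  \end{equation}
  With $b=1-t^2\in[0,1)$ we have $g'(t)^2=b^2/t^2$ and
  \[\e^{2g(t)}-1=\frac{\e^{-b}-1+b}{t^2}
    =\frac{b^2}{t^2}\int_0^1(1-\xi)\e^{-b\xi}\dd\xi.\]
  The integral decreases in $b$ and equals $1/\e$ for $b=1$. This proves
  \eqref{eq:g}.

  Now fix $z_1\in\varrho(T)$, a unit vector $x$ and a number $\theta>1$. Let
  $\varphi$ be as in Lemma~\ref{lem:derivatives}, put
  $L=\dist(z_1,\sigma(T))$ and define
  \[\psi(z)=\theta\sum_{j=1}^m g\bigl(\min\{|z-\lambda_j|/L,\,1\}\bigr),
    \qquad z\in\varrho(T).\]
  The function $\psi$ is continuous and nonnegative, and $\psi(z_1)=0$. Near a
  root $\lambda$ of $p$ of multiplicity $k$ we have
  \[\varphi(z)\le-k\log|z-\lambda|+O(1),\qquad
    \psi(z)\geq-\theta k\log|z-\lambda|+O(1).\]
  Hence $\varphi-\psi$ tends to $-\infty$ at every point of $\sigma(T)$. It
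  also does so for $z\to\infty$, and therefore it attains its maximum at some
  $z_0\in\varrho(T)$. In particular,
  \begin{equation}\label{eq:max}
    \varphi(z_0)-\psi(z_0)\geq\varphi(z_1).
  \end{equation}

  Let $t_j=|z_0-\lambda_j|/L$ and $J=\set{j}{t_j\le1}$. Near $z_0$ the function
  \[\tilde\psi(z)=\theta\sum_{j\in J}g(|z-\lambda_j|/L)\]
  is smooth and satisfies $\tilde\psi\geq\psi$, with equality at $z_0$. So
  $\varphi-\tilde\psi$ has a local maximum at $z_0$, which gives
  \[\nabla\varphi(z_0)=\nabla\tilde\psi(z_0),\qquad
    \Delta\varphi(z_0)\le\Delta\tilde\psi(z_0)=\frac{2\theta|J|}{L^2}.\]
  Let $\omega$ and $\nu$ be the numbers from Lemma~\ref{lem:derivatives} at
  the shift $z_0$, and put $\tau=\sqrt{\theta m}/L$. Then $\nu\le\tau$.
  Moreover, the Cauchy--Schwarz inequality and \eqref{eq:g} yield
  \[|\omega|^2\le\frac{\theta^2m}{L^2}\sum_{j\in J}g'(t_j)^2
    \le\e\tau^2\sum_{j\in J}\theta\bigl(\e^{2g(t_j)}-1\bigr)
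    \le\e\tau^2\bigl(\e^{2\psi(z_0)}-1\bigr).\]
  In the last step we used $\theta(\e^a-1)\le\e^{\theta a}-1$ and
  $(\e^a-1)+(\e^{a'}-1)\le\e^{a+a'}-1$ for $a,a'\geq0$. Consequently
  $|\omega|^2+\nu^2\le\e\tau^2\e^{2\psi(z_0)}$. We insert this into
  \eqref{eq:basic} and obtain with \eqref{eq:max}
  \[1\le\tau\bigl(\sqrt{\e}\,\e^{\psi(z_0)-\varphi(z_0)}+\gamma\bigr)
    \le\frac{\sqrt{\theta m}}{L}
    \left(\frac{\sqrt{\e}}{\|(T-z_1)^{-1}x\|}+\gamma\right).\]
  Letting $\theta\to1$ and taking the infimum over $x$ proves the claim for
  $z_1$.
\end{proof}

This is already enough for the conjecture of Herrero:

\begin{coroll}\label{cor:herrero}
  Let $A\in\mlin(H)$ be normal and $B\in\mlin(H)$ algebraic of degree at most
  $m$. Then
  \[\dist(z,\sigma(B))\le(2+\sqrt{\e})\sqrt m\,\|A-B\|,
    \qquad z\in\sigma(A).\]
  In particular, $B^m=0$ implies $\|A-B\|\geq\|A\|/(4\sqrt m)$.
\end{coroll}
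\begin{proof}
  If $z\in\sigma(A)\cap\varrho(B)$, then $\|(B-z)^{-1}\|\,\|A-B\|\geq1$, since
  otherwise $A-z$ would be invertible. Now apply
  Proposition~\ref{prop:barrier} to $B$ with $\gamma=2\|A-B\|$. For the second
  claim choose $z\in\sigma(A)$ with $|z|=\|A\|$.
\end{proof}

In Proposition~\ref{prop:barrier} the factor $\sqrt m$ multiplies both terms.
For the matching problem it has to be removed from the second one. To this end
we consider the powers of the shifted inverse, as in the classical proof that
the norm of a hyponormal operator equals its spectral radius \cite{Stampfli}.
This leads to our first main result:

\begin{theo}\label{theo:enclosure}
  Let $T$ be algebraic of degree $m$ and hyponormal up to $\gamma$. Then
  \begin{equation}\label{eq:enclosure}
    \dist(z,\sigma(T))\le\frac{3}{\|(T-z)^{-1}\|}+2\gamma\sqrt m,
    \qquad z\in\varrho(T).
  \end{equation}
  Hence $\sigma_\eps(T)\subset U_{3\eps+2\gamma\sqrt m}(\sigma(T))$ for every
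  $\eps>0$.
\end{theo}
\begin{proof}
  The case $\gamma=0$ follows from the case $\gamma>0$ by taking a limit.
  After dividing $T$ and $z$ by $\gamma$ we may thus assume $\gamma=1$. Let
  $R=(T-z)^{-1}$, let $x$ be a unit vector and put
  \[s_j=\frac{\|R^jx\|}{\|R^{j+1}x\|}\quad(j\geq0),\qquad
    s=s_0=\frac{1}{\|Rx\|}.\]
  The vector $y=R^{j+1}x/\|R^{j+1}x\|$ satisfies $\|(T-z)y\|=s_j$ and
  $\|Ry\|=1/s_{j+1}$. Since $\nu\le\|Ry\|$, Proposition~\ref{prop:basic} gives
  $s_{j+1}\le s_j+1$. Therefore
  \begin{equation}\label{eq:powers}
    \|R^{q+1}x\|=\frac{1}{s_0\cdots s_q}\geq\frac{1}{s(s+1)\cdots(s+q)},
    \qquad q\geq0.
  \end{equation}

  It suffices to show $\dist(z,\sigma(T))\le3s+2\sqrt m$, so suppose the
  opposite. Then every $\zeta$ with $|\zeta-z|\le3s$ has distance greater than
  $2\sqrt m$ from $\sigma(T)$, and Proposition~\ref{prop:barrier} implies
  $\|(T-\zeta)^{-1}\|\le\sqrt{\e}$. We apply Parseval's identity on the circle
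  $|\zeta-z|=3s$ to the series
  $(T-\zeta)^{-1}x=\sum_{q\geq0}(\zeta-z)^qR^{q+1}x$. Together with
  \eqref{eq:powers} this yields
  \begin{equation}\label{eq:parseval}
    \sum_{q=0}^\infty a_q^2\le\e s^2,\qquad\text{where}\quad
    a_0=1,\quad a_q=\prod_{j=1}^q\frac{3s}{s+j}.
  \end{equation}
  We distinguish three cases. If $s\le1$, then
  $a_0^2+a_1^2\geq\frac{13}{4}s^2$. If $1\le s\le3$, then
  \[a_2=\frac{9s}{s+3+2/s}\geq\frac{27}{20}s,\qquad a_3\geq\frac34a_2,\]
  and so $a_2^2+a_3^2\geq(\frac{27}{16})^2s^2$. Finally let $s\geq3$ and
  $k=\lfloor s\rfloor$. The factor $3s/(s+j)$ is at least $\frac32$ for
  $j\le k$ and at least $1$ for $j\le2k$. As $(\frac94)^k/(k+1)$ is increasing
  and equals $(\frac{27}{16})^2$ for $k=3$, we get
  \[\sum_{q=k}^{2k}a_q^2\geq(k+1)\Bigl(\frac94\Bigr)^k
    \geq\Bigl(\frac{27}{16}\Bigr)^2(k+1)^2\geq\Bigl(\frac{27}{16}\Bigr)^2s^2.\]
  Because $\frac{13}{4}>(\frac{27}{16})^2>2.8>\e$, each case contradicts
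  \eqref{eq:parseval}.
\end{proof}

\begin{remark}\label{rem:henrici}
  By Lemma~\ref{lem:hypo}(b), the theorem applies to every matrix
  $T\in\C^{n\times n}$ with $\gamma=\|T^*T-TT^*\|^{1/2}$. It encloses
  $\sigma_\eps(T)$ in discs of radius $3\eps+2\gamma\sqrt n$ around the
  eigenvalues. Henrici's estimate of the departure from normality
  \cite{Henrici} gives the radius $\eps+12^{-1/4}\gamma n$ in terms of the same
  quantity. Example~\ref{ex:shift} shows that the order $\sqrt n$ is optimal
  here too.
\end{remark}

\section{Arbitrary perturbations of a normal matrix}
\label{sec:matching}

In this section we prove the upper bound in \eqref{eq:main}. An enclosure of
$\sigma_\eps(B)$ carries no information on multiplicities, so we shall apply
Theorem~\ref{theo:enclosure} to a restriction of $B$ instead. The subspace
comes from the following standard use of Hall's marriage theorem, cf.\
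\cite{BDM}.

\begin{lemma}\label{lem:hall}
  Let $A,B\in\C^{n\times n}$ and $0\le\delta<d(A,B)$. Then there are sets
  $F\subset\sigma(A)$ and $G\subset\sigma(B)$ such that
  \[\dist(F,G)>\delta\qquad\text{and}\qquad\E_A(F)\cap\E_B(G)\neq\{0\}.\]
\end{lemma}
\begin{proof}
  The bipartite graph which joins $i$ to $j$ whenever
  $|\alpha_i-\beta_j|\le\delta$ has no perfect matching. By Hall's theorem
  there is a set $J$ of indices $j$ with fewer than $|J|$ neighbors. Let
  $G=\set{\beta_j}{j\in J}$ and
  $F=\set{\alpha\in\sigma(A)}{\dist(\alpha,G)>\delta}$. Then
  $\dim\E_B(G)\geq|J|$ and $\dim\E_A(F)>n-|J|$.
\end{proof}

A vector in such an intersection forces a shifted inverse to be large:

\begin{lemma}\label{lem:large}
  Let $A,B\in\C^{n\times n}$ with $A$ normal. Let $M$ be an invariant subspace
  of $B$ of dimension $k$, $T=B|_M$ and $F\subset\sigma(A)\cap\varrho(T)$. If
  $M\cap\E_A(F)\neq\{0\}$, then there exists $\alpha\in F$ with
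  \[\frac{1}{\|(T-\alpha)^{-1}\|}\le\sqrt k\,\|A-B\|.\]
\end{lemma}
\begin{proof}
  Let $P$ be the orthogonal projection onto $M$ and
  $K=\max_{\alpha\in F}\|(T-\alpha)^{-1}\|$. Choose an orthonormal basis
  $u_1,\dots,u_l$ of $\E_A(F)$ with $Au_i=\alpha_iu_i$. Since $M^\perp$ is
  invariant under $B^*$ and $A^*u_i=\overline{\alpha_i}u_i$, we have
  \[(T-\alpha_i)^*Pu_i=P(B-\alpha_i)^*u_i=P(B-A)^*u_i.\]
  Thus $\|Pu_i\|\le K\|P(B-A)^*u_i\|$. For a unit vector $x\in M\cap\E_A(F)$
  it follows that
  \[1=\sum_{i=1}^l|\iprod{x}{Pu_i}|^2
    \le K^2\sum_{i=1}^l\|P(B-A)^*u_i\|^2\le K^2k\|A-B\|^2,\]
  because the last sum is bounded by the squared Frobenius norm of
  $P(B-A)^*$, a matrix of rank at most $k$.
\end{proof}

We can now prove our second main result.

\begin{theo}\label{theo:matching}
  Let $A\in\C^{n\times n}$ be normal, let $B\in\C^{n\times n}$ be arbitrary,
  and let $m\le n$ be the degree of the minimal polynomial of $B$. Then
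  \[d(A,B)\le7\sqrt m\,\|A-B\|.\]
\end{theo}
\begin{proof}
  Put $\delta=7\sqrt m\,\|A-B\|$ and suppose that $d(A,B)>\delta$. Take $F$
  and $G$ from Lemma~\ref{lem:hall} and a nonzero vector
  $x\in\E_A(F)\cap\E_B(G)$. The Krylov subspace
  \[M=\spn\{x,Bx,\dots,B^{m-1}x\}\subset\E_B(G)\]
  is invariant under $B$ and has dimension at most $m$. The restriction
  $T=B|_M$ is algebraic of degree at most $m$, and it is hyponormal up to
  $2\|A-B\|$ by Lemma~\ref{lem:hypo}. From $\sigma(T)\subset G$ we get
  $F\subset\varrho(T)$. Let $\alpha\in F$ be the point given by
  Lemma~\ref{lem:large}. Then Theorem~\ref{theo:enclosure} leads to
  \[\delta<\dist(\alpha,G)\le\dist(\alpha,\sigma(T))
    \le3\sqrt m\,\|A-B\|+4\sqrt m\,\|A-B\|=\delta,\]
  which is a contradiction.
\end{proof}

The version of the Bauer--Fike theorem with multiplicities is usually stated
for diagonalizable matrices and with the factor $2n-1$, see
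\cite[Chapter~IV]{StewartSun}. It improves in the same way:

\begin{coroll}
  Let $A,B\in\C^{n\times n}$ and let $X$ be invertible with $X^{-1}AX$
  diagonal. Then
  \[d(A,B)\le7\sqrt n\,\|X\|\,\|X^{-1}\|\,\|A-B\|.\]
\end{coroll}
\begin{proof}
  Apply Theorem~\ref{theo:matching} to $X^{-1}AX$ and $X^{-1}BX$.
\end{proof}

\section{Normal perturbations of a normal matrix}
\label{sec:normal}

In this section both matrices are normal. From the previous sections we only
need Lemma~\ref{lem:hall}. The Fourier method of \cite{BDM,BDK} bounds the
product of two spectral projections by a multiple of $\|A-B\|$. We use in
addition that the common vector from Lemma~\ref{lem:hall} moves on the unit
sphere, so that its inner product with its initial position changes only to
second order.

Consider the even probability density $w(\xi)=\frac\pi4\cos\frac{\pi\xi}{2}$
on $[-1,1]$ and its Fourier transform
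\begin{equation}\label{eq:h}
  h(t)=\int_{-1}^1w(\xi)\e^{-\iu t\xi}\dd\xi
  =\frac{\cos t}{1-4t^2/\pi^2}
  =\prod_{j=1}^\infty\left(1-\frac{4t^2}{(2j+1)^2\pi^2}\right).
\end{equation}
The number $\int_0^\infty|h(t)|\dd t=\frac\pi2\Si(\pi)=2.909\ldots$, where
$\Si$ is the sine integral, is the constant obtained in \cite{BDK}. Below,
$J_0$ and $J_1=-J_0'$ denote the Bessel functions.

\begin{lemma}\label{lem:kernel}
  \begin{enumerate}
  \item For every $\kappa>1$ we have
    $\int_0^\infty h(t)\,\kappa J_1(\kappa t)\dd t=1$.
  \item For $v=\frac{21}{40}$ we have
    \[\int_0^{3\pi/2}h(t)\sin(vt)\dd t+\int_{3\pi/2}^\infty|h(t)|\dd t
      <\frac1v.\]
  \end{enumerate}
\end{lemma}
\begin{proof}
  \begin{enumerate}
  \item We use the Laplace transform
    \[\int_0^\infty\e^{-\zeta t}\kappa J_1(\kappa t)\dd t
      =1-\frac{\zeta}{\sqrt{\zeta^2+\kappa^2}},\qquad\Real\zeta>0.\]
    Put $\zeta=\eta+\iu\xi$, integrate against $w(\xi)$ and let
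    $\eta\to0$. The left-hand side converges to the integral in question,
    since $h$ is integrable and $J_1$ is bounded. On the right-hand side the
    integrand converges uniformly to
    $w(\xi)\bigl(1-\iu\xi/\sqrt{\kappa^2-\xi^2}\bigr)$, whose integral is $1$.
  \item For $t>\pi/2$ we have
    $|h(t)|=\frac\pi4|\cos t|\bigl(\frac{1}{t-\pi/2}-\frac{1}{t+\pi/2}\bigr)$.
    As $|\cos t|$ has period $\pi$, the second integral telescopes to
    \[\frac\pi4\int_\pi^{2\pi}\frac{|\sin t|}{t}\dd t
      =\frac\pi4\bigl(\Si(\pi)-\Si(2\pi)\bigr)<0.341,\]
    where $\Si(\pi)=1.85193\ldots$ and $\Si(2\pi)=1.41815\ldots$ were used.

    To the first integral we apply Simpson's rule with the nodes $j\pi/4$,
    $j=0,\dots,6$. The values of $f(t)=h(t)\sin(vt)$ at these nodes, rounded
    upwards, are
    \[0,\quad0.3779,\quad0.5768,\quad0.5345,\quad0.3324,\quad0.1188,\quad0.\]
    Hence the Simpson sum is at most $\frac{\pi}{12}\cdot5.9432<1.556$. From
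    $f(t)=\int_{-1}^1w(\xi)\sin((v+\xi)t)\dd\xi$ and
    $\int_{-1}^1\xi^2w(\xi)\dd\xi=1-8/\pi^2<0.19$ we obtain
    \[|f^{(4)}(t)|\le\int_{-1}^1(v+\xi)^4w(\xi)\dd\xi
      \le v^4+0.19\,(6v^2+1)<0.6.\]
    The quadrature error is therefore at most
    $\frac{1}{180}\cdot\frac{3\pi}{2}\cdot(\frac\pi4)^4\cdot0.6<0.006$.
    Altogether the left-hand side is less than $1.903<\frac{40}{21}$.\qedhere
  \end{enumerate}
\end{proof}

\begin{theo}\label{theo:normal}
  If $A,B\in\C^{n\times n}$ are normal, then
  \[d(A,B)\le\tfrac{40}{21}\|A-B\|\le1.91\,\|A-B\|.\]
\end{theo}
\begin{proof}
  Suppose that the first inequality fails. After scaling we have
  $\|A-B\|=v=\frac{21}{40}$ and $d(A,B)>1$. By Lemma~\ref{lem:hall} there are
  sets $F$, $G$ with $\dist(F,G)>1$ and a unit vector
  \[x=\sum_{\alpha\in F}x_\alpha=\sum_{\beta\in G}y_\beta,\qquad
    Ax_\alpha=\alpha x_\alpha,\quad By_\beta=\beta y_\beta.\]
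  Let $A_\vartheta$ and $B_\vartheta$ be the Hermitian parts of
  $\e^{-\iu\vartheta}A$ and $\e^{-\iu\vartheta}B$, and define
  \[u_\vartheta(t)=\e^{-\iu tA_\vartheta}\e^{\iu tB_\vartheta}x,\qquad
    \Phi(t)=\frac{1}{2\pi}\int_0^{2\pi}
    \Real\iprod{u_\vartheta(t)}{x}\dd\vartheta.\]
  The curve $u_\vartheta$ starts at $x$ and runs on the unit sphere with speed
  at most $\|A_\vartheta-B_\vartheta\|\le v$. Its spherical distance
  $\arccos\Real\iprod{u_\vartheta(t)}{x}$ from $x$ is thus at most $vt$ for
  $t\geq0$. Consequently
  \begin{equation}\label{eq:Phi}
    \Phi(0)=1,\qquad|\Phi'|\le v,\qquad
    \Phi(t)\geq\cos(vt)\quad\text{for }0\le t\le\pi/v.
  \end{equation}

  By normality, $A_\vartheta x_\alpha=\Real(\e^{-\iu\vartheta}\alpha)x_\alpha$
  and $B_\vartheta y_\beta=\Real(\e^{-\iu\vartheta}\beta)y_\beta$. Carrying
  out the integration over $\vartheta$ gives
  \[\Phi(t)=\sum_{\alpha\in F}\sum_{\beta\in G}
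    \Real\iprod{y_\beta}{x_\alpha}\,J_0(|\alpha-\beta|t).\]
  The coefficients add up to $1$, and so Lemma~\ref{lem:kernel}(a) implies
  $-\int_0^\infty h\Phi'\dd t=1$.

  The product in \eqref{eq:h} shows that $h$ decreases from $1$ to $0$ on
  $[0,3\pi/2]$. Since $3\pi/2<\pi/v$, we may use \eqref{eq:Phi} between two
  integrations by parts and get
  \begin{align*}
    -\int_0^{3\pi/2}h\Phi'\dd t&=1+\int_0^{3\pi/2}h'\Phi\dd t\\
    &\le1+\int_0^{3\pi/2}h'(t)\cos(vt)\dd t
    =v\int_0^{3\pi/2}h(t)\sin(vt)\dd t.
  \end{align*}
  On the remaining half-line we use $|\Phi'|\le v$. It follows that
  \[1\le v\int_0^{3\pi/2}h(t)\sin(vt)\dd t+v\int_{3\pi/2}^\infty|h(t)|\dd t,\]
  which contradicts Lemma~\ref{lem:kernel}(b).
\end{proof}

\section{Examples}\label{sec:examples}

It remains to show that the square roots in Theorems~\ref{theo:matching}
and~\ref{theo:enclosure} cannot be avoided. The first example is a version of
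the gradual exchange construction in \cite{Berg,Herrero}. We give the details
in order to obtain the explicit lower bound in \eqref{eq:main}.

\begin{example}\label{ex:berg}
  Let $r\geq2$ be an integer and $l=4r$. Let $D=\diag(0,1,\dots,r)$ act on
  $\C^{r+1}$ with the standard basis $b_0,\dots,b_r$, and let $Q$ be the
  $2\times2$ rotation by the angle $\pi/(2l)$. We define $D_1$ to be
  $(j-\frac12)Q$ on $\spn\{b_{j-1},b_j\}$ for every odd $j\in\{1,\dots,r\}$,
  and to agree with $D$ on any basis vector that is left over. The matrix
  $D_2$ is defined in the same way with the even $j\in\{1,\dots,r\}$. In
  particular $D_2b_0=0$, and
  \[\|D_i-D\|\le\frac12+r\|Q-I\|\le\frac12+\frac\pi8<1,\qquad i=1,2.\]
  On $(\C^{r+1})^{2l}$ we consider the cyclic block shifts
  \begin{align*}
    A(x_1,\dots,x_{2l})&=(Dx_{2l},Dx_1,\dots,Dx_{2l-1}),\\
    B(x_1,\dots,x_{2l})&=(D_2x_{2l},D_1x_1,\dots,D_1x_l,
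      D_2x_{l+1},\dots,D_2x_{2l-1}).
  \end{align*}
  Then $\|A-B\|<1$. The matrix $A$ is the tensor product of $D$ with a unitary
  matrix, so it is normal with spectral radius $r$.

  We claim that $B$ is nilpotent. The matrix $B^{2l}$ is block diagonal, and
  its blocks arise from the product $C=D_2^lD_1^l$ by cyclic permutations of
  the factors. Hence all of them have the same eigenvalues as $C$. Since $Q^l$
  is a rotation by $\pi/2$, the matrix $D_i^l$ interchanges the two basis
  vectors of each of its pairs, up to scalar factors. Again up to such
  factors, $C$ therefore acts as
  \[b_0\mapsto b_2\mapsto b_4\mapsto\dots\mapsto b_3\mapsto b_1\mapsto0,\]
  ascending through the even indices and then descending through the odd ones.
  This proves the claim, and it follows that $d(A,B)=r$.

  The matrices have size $8r(r+1)$. Given $n\geq48$, we take the largest $r$
  with $8r(r+1)\le n$ and add a zero block to $A$ and $B$. Then
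  $n<8(r+1)(r+2)\le24r^2$, and thus $c_n\geq r>\frac15\sqrt n$. For $n<48$ the
  pair $A=I$, $B=0$ shows $c_n\geq1>\frac17\sqrt n$. This completes the proof
  of \eqref{eq:main}, and it shows that the order in
  Corollary~\ref{cor:herrero} is optimal as well.
\end{example}

\begin{example}\label{ex:shift}
  On $\C^m$ with the standard basis $b_0,\dots,b_{m-1}$ let $Tb_0=0$ and
  $Tb_j=\sqrt j\,b_{j-1}$ for $j\geq1$. Then $\sigma(T)=\{0\}$ and
  \[TT^*-T^*T=\diag(1,\dots,1,1-m)\le I,\]
  so $T$ is hyponormal up to $1$. Fix $0<t<1$, let $z=t\sqrt m$ and consider
  the vector $x$ with the entries $x_j=z^j/\sqrt{j!}$. It satisfies
  $(T-z)x=-zx_{m-1}b_{m-1}$. With $k=\lceil tm\rceil$ we have
  $x_j\le\sqrt t\,x_{j-1}$ for $j\geq k$. For large $m$ this gives
  \[\frac{1}{\|(T-z)^{-1}\|}\le\frac{\|(T-z)x\|}{\|x\|}
    \le\sqrt m\;t^{(m-1-k)/2},\]
  and the right-hand side tends to $0$ as $m\to\infty$. Hence, for every fixed
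  $\eps>0$ and all large $m$, the set $\sigma_\eps(T)$ contains a point at
  distance $t\sqrt m$ from the spectrum. The order $\sqrt m$ in
  Theorem~\ref{theo:enclosure} is therefore optimal, and in
  Proposition~\ref{prop:barrier} even the coefficient $1$ of $\gamma\sqrt m$
  cannot be lowered.

  Finally, $T$ is the restriction to an invariant subspace of the shift $S$ on
  $\C^{2m}$ with the weights $\sqrt{\min\{j,2m-j\}}$, $j=1,\dots,2m-1$. This
  matrix is nilpotent and satisfies $\|S^*S-SS^*\|=1$ and
  $\sigma_\eps(S)\supset\sigma_\eps(T)$, which proves the last assertion of
  Remark~\ref{rem:henrici}.
\end{example}

\end{document}
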